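\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}

\title[A short proof of Bedert's lower bound]{A short proof of Bedert's lower bound for the number of zeros of cosine polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Littlewood asked for the least number $Z(N)$ of zeros in a period of a sum of $N$ cosines with distinct non-negative integer frequencies. Bedert showed that $Z(N)\geqslant(\log\log N)^{1-o(1)}$, as a case of a theorem on cosine polynomials with bounded integer coefficients. We give a short proof of his general theorem, using only the McGehee--Pigno--Smith inequality, the pigeonhole principle and partial summation. A further pigeonhole argument gives $Z(N)\geqslant(\log N)^{1/4-o(1)}$.
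\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Problem 22 of Littlewood's collection \cite{littlewood} can be put as follows. We write $Z(g)$ for the number of zeros of a function $g$ in $[0,2\pi]$.
\begin{prob}
Let $Z(N)$ be the minimum of $Z\left(\sum_{n\in A}\cos nt\right)$ over all sets $A$ of $N$ non-negative integers. How fast does $Z(N)$ grow?
\end{prob}
Littlewood expected an answer close to $N$. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{befl} refuted this, and the upper bound now stands at $O((N\log N)^{2/3})$ by work of Konyagin \cite{konyaginzeros} and of Ju\v skevi\v cius and Sahasrabudhe \cite{js}. In the other direction, Erd\'elyi \cite{erdelyi1} and Sahasrabudhe \cite{sahasrabudhe} showed that $Z(N)\to\infty$. The latter obtained the rate $(\log\log\log N)^{1/2-o(1)}$, and Erd\'elyi \cite{erdelyi2} raised the exponent to $1-o(1)$. Bedert \cite{bedert} then removed one logarithm.

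These lower bounds apply to all polynomials
\begin{equation}\label{eq:g}
g(t)=\sum_{n=0}^N a_n\cos nt,\qquad a_n\in S,
\end{equation}
where $S\subset\mathbf Z$ is finite. Put $M=\max_{s\in S}|s|$. Bedert's result is the following.
\begin{theorem}[\cite{bedert}, Theorem 1.3]\label{thm:bedert}
Let $g$ be as in \eqref{eq:g}, with $|g(0)|\geqslant16$ and with at least one zero. Then, for an absolute constant $c>0$,
\[
Z(g)\geqslant\frac{c}{1+\log M}\cdot\frac{\log\log|g(0)|}{\log\log\log|g(0)|}.
\]
\end{theorem}
The two provisos are left implicit in \cite{bedert}. The first makes the triple logarithm positive. The second is necessary, as $g\equiv16$ shows.

The proof in \cite{bedert} rests on a structure theory for the coefficients of $g$, developed in \cite{sahasrabudhe,erdelyi2} by means of determinant bounds, linear recurrences and cyclotomic polynomials. Our aim is to give a proof that needs none of this theory. It yields a slightly sharper statement.
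\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. If $g\not\equiv0$ is as in \eqref{eq:g} and changes sign $d-1$ times in $(0,\pi)$, then
\begin{equation}\label{eq:main}
|g(0)|\leqslant\exp\left((2dM)^{Cd}\right).
\end{equation}
Consequently, if $|g(0)|\geqslant16$, then
\begin{equation}\label{eq:main2}
Z(g)+1\gg\frac{\log\log|g(0)|}{\log M+\log\log\log|g(0)|}.
\end{equation}
\end{theorem}
Theorem \ref{thm:bedert} follows at once. Moreover, \eqref{eq:main} shows that its second proviso holds automatically when $|g(0)|>\exp((2M)^C)$.

For non-negative coefficients the method gains another exponential. We know of no earlier bound for $Z(N)$ of this strength.
\begin{theorem}\label{thm:positive}
If in Theorem \ref{thm:main} all the $a_n$ are non-negative, then $\log g(0)\ll d^4M^2\log^2(2dM)$. In particular, for large $N$,
\[
Z(N)\gg\frac{(\log N)^{1/4}}{(\log\log N)^{1/2}}.
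\]
\end{theorem}

\section{Notation, prerequisites and organisation of the paper}
All constants implied by $O$ and $\ll$ are absolute. For a trigonometric polynomial $u(t)=\sum_n\hat u(n)e^{int}$ we put
\[
\|u\|_1=\frac1{2\pi}\int_0^{2\pi}|u(t)|\,dt,\qquad \|u\|_A=\sum_n|\hat u(n)|,\qquad \nu(u)=\#\{n:\hat u(n)\neq0\}.
\]
Throughout, $g$ is as in Theorem \ref{thm:main}, and we may assume that $g(0)\neq0$. Its sign changes in $(0,\pi)$ are $t_1<\dots<t_{d-1}$, and we set $t_0=0$ and $t_d=\pi$. We work with
\[
f(t)=2g(t)=\sum_{n\in\mathbf Z}b_ne^{int},
\]
whose coefficients are integers with $|b_n|\leqslant2M$. For $q\geqslant1$, the positive integer
\[
E_q=\|(1-e^{iqt})f\|_A=\sum_{n\in\mathbf Z}|b_n-b_{n-q}|
\]
measures how far $(b_n)$ is from having period $q$.

\bigskip

We keep the two-step plan of \cite{sahasrabudhe,erdelyi2,bedert}. Section \ref{sec:3} bounds $|g(0)|$ in terms of $d$, $M$, $q$ and $E_q$. Section \ref{sec:4}, which contains the new idea, finds a $q$ for which $E_q$ is small. Section \ref{sec:5} combines the two and completes the proof of Theorems \ref{thm:bedert} and \ref{thm:main}. Section \ref{sec:6} is needed only for Theorem \ref{thm:positive}.

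\bigskip

Both steps compare two estimates for the $L^1$ norm of a polynomial $u=f|P|^2$, where $P\not\equiv 0$ is a trigonometric polynomial with integer coefficients. As in the earlier papers, the lower bound comes from Littlewood's $L^1$ conjecture, proved in \cite{konyagin} and \cite{mps}. This is the only result we quote.
\begin{theorem}[McGehee, Pigno and Smith \cite{mps}]\label{thm:mps}
For integers $n_1<\dots<n_k$ and complex numbers $\alpha_1,\dots,\alpha_k$,
\[
\Big\|\sum_{j=1}^k\alpha_je^{in_jt}\Big\|_1\gg\sum_{j=1}^k\frac{|\alpha_j|}{j}.
\]
\end{theorem}
Since $u$ has integer coefficients, this gives
\begin{equation}\label{eq:lower}
\log\nu(u)\ll\|u\|_1.
\end{equation}
The upper bound goes through the primitive of $u$, as in \cite[Lemma 3.4]{erdelyi2} and \cite[Section 3]{bedert}. The function $u$ is real and even, and does not change sign on any $[t_{j-1},t_j]$. Hence
\begin{equation}\label{eq:upper}
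\|u\|_1=\frac1\pi\sum_{j=1}^d\Big|\int_{t_{j-1}}^{t_j}u\Big|\leqslant d\max_{1\leqslant j\leqslant d}\Big|\int_0^{t_j}u\Big|,
\end{equation}
where
\begin{equation}\label{eq:primitive}
\int_0^xu=\hat u(0)x+\sum_{n\neq0}\hat u(n)\frac{\sin nx}{n}.
\end{equation}

\section{$L^1$ bounds for polynomials with nearly periodic coefficients}\label{sec:3}
The result of this section is a variant of \cite[Proposition 3.1]{bedert}, from which we take the idea of multiplying by a squared kernel. In place of the analysis of sine integrals given there, we split the sum \eqref{eq:primitive} in two. Erd\'elyi \cite[Lemma 3.2]{erdelyi2} splits similar sums at $n=1/x$; we do so at $n=E_q/x$.
\begin{proposition}\label{prop:periodic}
Let $q\geqslant1$, let $D(t)=\sum_{k=0}^{q-1}e^{ikt}$ and let $h=f|D|^2$. Then
\[
\log\frac{|g(0)|}{M}\leqslant\log\nu(h)\ll\|h\|_1\ll dMq^2\log(2E_q).
\]
\end{proposition}
\begin{proof}
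The coefficients $c_n=\hat h(n)$ satisfy $|c_n|\leqslant2Mq^2$. So $2q^2|g(0)|=|h(0)|\leqslant2Mq^2\nu(h)$, which is the first inequality. The second is \eqref{eq:lower}.

For the third, fix $x\in(0,\pi]$ and put $T=E_q/x$. Then
\[
\Big|\sum_{1\leqslant n\leqslant T}c_n\frac{\sin nx}{n}\Big|\leqslant2Mq^2\sum_{1\leqslant n\leqslant T}\min\Big(x,\frac1n\Big)\ll Mq^2\log(2E_q).
\]
Sums of $\sin nx$ over intervals are at most $1/\sin(x/2)\leqslant\pi/x$ in modulus. By partial summation, $|\sum_{T<n\leqslant m}n^{-1}\sin nx|\leqslant\pi/(Tx)=\pi/E_q$ for every $m$. Also $(1-e^{it})h=(1-e^{iqt})f\overline D$, so that $\sum_m|c_m-c_{m+1}|\leqslant qE_q$. Therefore
\[
\Big|\sum_{n>T}c_n\frac{\sin nx}{n}\Big|=\Big|\sum_{m>T}(c_m-c_{m+1})\sum_{T<n\leqslant m}\frac{\sin nx}{n}\Big|\leqslant\pi q.
\]
By \eqref{eq:primitive} we get $\int_0^xh\ll Mq^2\log(2E_q)$, and \eqref{eq:upper} finishes the proof.
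\end{proof}

\section{Structural results for polynomials with few sign changes}\label{sec:4}
We now show that the coefficients of $f$ are nearly periodic.
\begin{proposition}\label{prop:structure}
There is a positive integer $q\leqslant(2dM)^{O(d)}$ such that
\[
\log(2E_q)\ll d^2M\log(2dM).
\]
\end{proposition}
This replaces \cite[Proposition 4.4]{bedert}, which has a somewhat smaller period but allows a number of exceptions that is doubly exponential in $d$. The earlier arguments multiply $f$ by $\prod_j(\cos t-\cos t_j)$ to remove its sign changes, and must then deal with coefficients that are no longer integers. We keep the sign changes, and use a multiplier with integer coefficients that is merely small at the $t_j$.
\begin{lemma}\label{lem:key}
There is an absolute constant $c_0\in(0,1]$ with the following property. Let $L\geqslant1$, let $P(t)=\sum_{k=0}^Lp_ke^{ikt}$ be non-zero with integer coefficients, and put $W=\|P\|_A$. If $|P(t_j)|\leqslant c_0/(dMW)$ for $1\leqslant j\leqslant d$, then
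\[
\log(2\|fP\|_A)\ll dMW^2\log(2L).
\]
\end{lemma}
For the main theorem only $P=1-e^{iqt}$ is needed. The idea is that the primitive of $f|P|^2$ is approximately $\overline P$ times that of $fP$. So \eqref{eq:upper} bounds $\|f|P|^2\|_1$ by a small multiple of $\log\|fP\|_A$ plus an error term, whereas \eqref{eq:lower} bounds it below by a fixed multiple. To pass between the multipliers $|P|^2$ and $P$ we use Parseval's identity; related statements are proved combinatorially in \cite[Section 3]{sahasrabudhe} and \cite[Lemma 3.7]{erdelyi2}.
\begin{proof}
Put $v=fP$, $u=v\overline P=f|P|^2$ and $E=\|v\|_A\geqslant1$. The coefficients of $v$ and $u$ are integers of modulus at most $2MW$ and $2MW^2$ respectively. Since $|v|^2=fu$, Parseval's identity gives
\[
E\leqslant\sum_n|\hat v(n)|^2=\sum_nb_n\hat u(n)\leqslant4M^2W^2\nu(u).
\]
By \eqref{eq:lower},
\begin{equation}\label{eq:Elower}
\log(2E)\ll\log(2MW)+\|u\|_1.
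\end{equation}

Next let $x\in[0,\pi]$. Put $\kappa(n)=1/n$ for $n\neq0$ and $\kappa(0)=0$. As $\hat u(n)=\sum_kp_k\hat v(n+k)$, the sum in \eqref{eq:primitive} is the imaginary part of
\[
\sum_n\hat u(n)\kappa(n)e^{inx}=\sum_{k=0}^Lp_ke^{-ikx}\sum_m\hat v(m)\kappa(m-k)e^{imx}.
\]
We replace $\kappa(m-k)$ by $\kappa(m)$. This costs $O(MW^2\log(2L))$, because
\[
\sum_m|\kappa(m-k)-\kappa(m)|=4\Big(1+\frac12+\dots+\frac1k\Big)\qquad(k\geqslant1),
\]
the sums over $m<0$ and over $m>k$ being telescoping. What remains is $\overline{P(x)}\sum_m\hat v(m)\kappa(m)e^{imx}$, and
\[
\sum_{m\neq0}\frac{|\hat v(m)|}{|m|}\leqslant\sum_{0<|m|\leqslant E}\frac{2MW}{|m|}+\sum_{|m|>E}\frac{|\hat v(m)|}{E}\ll MW\log(2E).
\]
Together with $\hat u(0)x\ll MW^2$, this shows that
\[
\int_0^xu\ll MW^2\log(2L)+|P(x)|\,MW\log(2E).
\]
Take $x=t_j$ and apply \eqref{eq:upper} and \eqref{eq:Elower}. We obtain
\[
\log(2E)\leqslant C_1\Big(dMW^2\log(2L)+dMW\max_{1\leqslant j\leqslant d}|P(t_j)|\cdot\log(2E)\Big)
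\]
with an absolute constant $C_1\geqslant1$. If $c_0=1/(2C_1)$, the second term on the right contributes at most $\frac12\log(2E)$, and the lemma follows.
\end{proof}
\begin{proof}[Proof of Proposition \ref{prop:structure}]
We use Dirichlet's pigeonhole argument. Put $\varepsilon=c_0/(2dM)$ and cut the unit circle into $Q=\lceil2\pi/\varepsilon\rceil$ equal arcs. Two of the points $(e^{irt_1},\dots,e^{irt_d})$ with $0\leqslant r\leqslant Q^d$ lie in the same product of arcs. Hence some $1\leqslant q\leqslant Q^d$ satisfies $|1-e^{iqt_j}|\leqslant\varepsilon$ for all $j$. Lemma \ref{lem:key} with $P=1-e^{iqt}$, $W=2$ and $L=q$ gives $\log(2E_q)\ll dM\log(2q)\ll d^2M\log(2dM)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:5}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:bedert}]
Take $q$ from Proposition \ref{prop:structure}. By Proposition \ref{prop:periodic},
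\[
\log|g(0)|\ll dMq^2\cdot d^2M\log(2dM)\leqslant(2dM)^{O(d)},
\]
which is \eqref{eq:main}.

Now suppose that $|g(0)|\geqslant16$ and put $y=\log\log|g(0)|$. Then $y>1.01$, so $\log y\gg1$, and \eqref{eq:main} says that $y\leqslant Cd\log(2dM)$. Either $d\geqslant y$, or $\log(2dM)\ll\log M+\log y$. In both cases $d\gg y/(\log M+\log y)$, and \eqref{eq:main2} follows since $Z(g)+1\geqslant d$.

Finally, $\log M+\log y\ll(1+\log M)\log y$, and $Z(g)+1\leqslant2Z(g)$ if $g$ has a zero. This gives Theorem \ref{thm:bedert}.
\end{proof}

\section{Non-negative coefficients}\label{sec:6}
The only exponential loss above is the factor $q^2$ in Proposition \ref{prop:periodic}. It arises because the coefficients of $h$ may be as large as $2Mq^2$, while \eqref{eq:lower} uses only that the non-zero ones have modulus at least $1$. When all $b_n\geqslant0$, we recover most of this factor by showing that the support of $(b_n)$ has few long gaps. For this we apply Lemma \ref{lem:key} to a polynomial of low degree, found by a classical pigeonhole argument in the manner of Bloch and P\'olya \cite{bp}.
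\begin{lemma}\label{lem:gaps}
There are positive integers $L\ll d\log(2dM)$ and $X$, with $\log(2X)\ll d^3M\log^3(2dM)$, and intervals $I_1,\dots,I_X$ covering $\{n:b_n\neq0\}$, such that any $L$ consecutive integers in one of these intervals include an $n$ with $b_n\neq0$.
\end{lemma}
\begin{proof}
Consider the $2^L$ polynomials $\sum_{k=0}^{L-1}\delta_ke^{ikt}$ with $\delta_k\in\{0,1\}$. Their values lie in the disc $|z|\leqslant L$, which can be covered by at most $(5dML^2/c_0)^2$ sets of diameter at most $c_0/(dML)$. If $L=\lceil C_2d\log(2dM)\rceil$ for a large absolute constant $C_2$, then $2^L>(5dML^2/c_0)^{2d}$. So two of the polynomials differ by at most $c_0/(dML)$ at each of $t_1,\dots,t_d$. Their difference $P=\sum_kp_ke^{ikt}$ has $\|P\|_A\leqslant L$, and Lemma \ref{lem:key} gives
\[
\log(2\|fP\|_A)\ll dML^2\log(2L)\ll d^3M\log^3(2dM).
\]
Let $X$ be the number of $m$ with $b_m\neq0$ and $b_{m+1}=\dots=b_{m+L}=0$. If $\ell<L$ is the degree of $P$, then $\widehat{fP}(m+\ell)=p_\ell b_m\neq0$ for each such $m$. Hence $X\leqslant\|fP\|_A$. Cutting the support of $(b_n)$ after each such $m$ leaves $X$ pieces, in which neighbouring elements differ by at most $L$. Take the $I_i$ to be the intervals that these pieces span.
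\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:positive}]
Take $L$, $X$ and the $I_i$ from Lemma \ref{lem:gaps}. Let $q_0$ be the integer from Proposition \ref{prop:structure}, and put $q=Lq_0$. By the triangle inequality $E_q\leqslant LE_{q_0}$, so we still have
\[
\log(2q)\ll d\log(2dM),\qquad\log(2E_q)\ll d^2M\log(2dM).
\]
The polynomial $h$ of Proposition \ref{prop:periodic} has coefficients
\[
\hat h(n)=\sum_{r=0}^{q-1}\sum_{s=0}^{q-1}b_{n+r-s}.
\]
If $[n-q,n+q]$ lies in some $I_i$, then each inner sum is at least $q/L$, because the $b_m$ are non-negative integers. In this case $\hat h(n)\geqslant q^2/L$. For any other $n$ with $\hat h(n)\neq0$, the interval $[n-q,n+q]$ contains an endpoint of some $I_i$, and there are at most $Y=6qX$ such $n$. Theorem \ref{thm:mps} and Proposition \ref{prop:periodic} therefore give
\[
\frac{q^2}{L}\sum_{Y<j\leqslant\nu(h)}\frac1j\ll\|h\|_1\ll dMq^2\log(2E_q).
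\]
The factors $q^2$ cancel. Since $g(0)\leqslant M\nu(h)$, we conclude that
\[
\log g(0)\ll\log(2MY)+LdM\log(2E_q)\ll d^4M^2\log^2(2dM).
\]
For $g=\sum_{n\in A}\cos nt$ with $|A|=N$ we have $M=1$ and $g(0)=N$. Thus $\log N\ll d^4\log^2(2d)$, and the bound for $Z(N)$ follows from $Z(g)\geqslant d-1$.
\end{proof}

\end{document}
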